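\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\HH}{H}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\title[The Clemens--Griffiths obstruction over $\mathbb{Z}$]
{Cubic threefolds and the Clemens--Griffiths obstruction over $\mathbb{Z}$}
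\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth cubic threefold has good reduction if and only if its
intermediate Jacobian reduces to an abelian variety which is not a product of
Jacobians. There is no restriction on the characteristic. As an application, we
show that the arithmetic Torelli map is proper over the complement of the
Jacobian locus, and we determine the closure of its image over $\ZZ$. Away from
characteristic $2$ we also characterise the image by the theta divisor.
\end{abstract}

\maketitle
\thispagestyle{empty}
\tableofcontents

\section{Introduction}

Clemens and Griffiths \cite{CG} proved that a smooth complex cubic threefold $X$
is not rational, by showing that its intermediate Jacobian $JX$ is not a product
of Jacobians of curves. Ciurca \cite{Ciu} recently completed the extension of this
theorem to all fields. He also constructed $JX$ in families over $\ZZ$, following
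Achter's construction over $\ZZ[\frac12]$ in \cite{Ach}, and proved that $JX$
determines $X$. So if $X$ has good reduction, then $JX$ has good reduction and its
special fibre is not a product of Jacobians.

We prove the converse. The obstruction to rationality survives a degeneration
precisely when the cubic threefold itself does.

\begin{mainthm}\label{thmA}
Let $R$ be any discrete valuation ring, and let $X$ be a smooth cubic threefold
over its fraction field. The following are equivalent.
\begin{enumerate}
\item $X$ is the generic fibre of a smooth cubic hypersurface in $\PP^4_R$.
\item $JX$ has good reduction, and its special fibre is not a product of Jacobians.
\end{enumerate}
More generally, let $X$ be a smooth cubic threefold over the function field of a
normal integral Noetherian scheme $S$, and suppose that $JX$ extends to a
principally polarised abelian scheme $\mathcal{A}$ over $S$. Then the points $s$
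for which $\mathcal{A}_s$ is a product of Jacobians form the support of an
effective Cartier divisor, possibly empty. Its complement is the largest open set
over which $X$ extends to a family of smooth cubic threefolds.
\end{mainthm}

\noindent The residue field may be imperfect, and no extension of $R$ is needed.
By the criterion of N\'eron--Ogg--Shafarevich, the first half of (2) says that
$\HH^3(X_{\overline K},\mathbb{Q}_\ell)$ is unramified, where $K$ is the fraction
field and $\ell$ is invertible in $R$. It follows from Theorem \ref{thmA} that the
arithmetic Torelli map is proper over the complement of the Jacobian locus in
$\mathcal{A}_{5,1}$ (Corollary \ref{proper}).

The second half of (2) cannot be omitted in any characteristic. We can say exactly
which products of Jacobians occur, and the answer is the same at every prime.

\begin{mainthm}\label{thmB}
Let $k$ be an algebraically closed field. The closure in $\mathcal{A}_{5,1}\otimes k$
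of the locus of intermediate Jacobians of smooth cubic threefolds is obtained by
adding the following, where $C_g$ denotes a smooth curve of genus $g$:
\begin{enumerate}[\rm(i)]
\item $JC_5$, with $C_5$ hyperelliptic;
\item $JC_1\times JC_4$, where $C_4$ has a theta characteristic with $h^0=2$;
\item $JC_2\times JC_3$, with $C_3$ hyperelliptic;
\item all products of three or more non-zero principally polarised abelian varieties.
\end{enumerate}
This closure is the fibre over $k$ of the closure, taken over $\ZZ$, of the
characteristic $0$ locus.
\end{mainthm}

\noindent Over $\mathbb{C}$ the closure was determined by Casalaina-Martin and Laza
\cite{CML}, building on \cite{CMF,CM} and on Collino's hyperelliptic degenerations
\cite{Col}. Their work gives Theorem \ref{thmA} in residue characteristic $0$. We
know of no earlier result of this kind in positive or mixed characteristic, even
away from $2$. Our proof of Theorem \ref{thmA} does not use the complex case. In
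Theorem \ref{thmB} we use it to see that every item on the list occurs.

Finally we turn to the image itself. Casalaina-Martin and Friedman \cite{CMF} showed
that a complex principally polarised abelian fivefold is the intermediate Jacobian
of a smooth cubic threefold if its theta divisor has a unique singular point, and
this point has multiplicity $3$. A lifting argument gives the following version.

\begin{mainthm}\label{thmC}
Let $(A,\Theta)$ be a principally polarised abelian fivefold over an algebraically
closed field of characteristic not $2$. Then $(A,\Theta)$ is the intermediate
Jacobian of a smooth cubic threefold if and only if $\Theta$ has a unique singular
point, at which the projectivised tangent cone is a smooth cubic.
\end{mainthm}

\noindent We have not been able to decide whether Theorem \ref{thmC} holds in
characteristic $2$. We also do not obtain a stronger form of non-rationality. Over
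$\mathbb{C}$, the fourfold $X\times\PP^1$ is never rational \cite{GX}, and a very
general $X$ is not stably rational \cite{EGFS}, although some are \cite{TZ}. We
do not extend these results to positive characteristic.

\subsection{What changes in characteristic $2$}
As in \cite{CMF,CML}, we project from a line and compare the singularities of a
degenerate cubic with those of its discriminant quintic. Over $\mathbb{C}$ one then
uses Allcock's classification of semistable cubics \cite{All} and the theory of
admissible double covers \cite{Bea77,ABH}. In residue characteristic $2$ an \'etale
double cover can degenerate to a wildly ramified or inseparable one, so this theory
does not apply.

We avoid describing the whole degenerate cover. It is enough that it be \'etale
over a single isolated singular point of the quintic. This forces the covering
involution to move a component of positive genus in a semistable model, and such a
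component splits off from the Prym variety. The last fact is classical in the tame
case \cite{Bea77}. Once one Jacobian has split off, the Fano surface and
Matsusaka's criterion take care of the remaining factor.

The secant variety of the rational normal quartic is semistable but has no isolated
singular point. Over $\mathbb{C}$ it is treated by a separate analysis. We use a
dimension count to show that a degeneration always has another semistable model.

\subsection*{Outline of the paper}
In \S2 we find Jacobian factors in the reduction of a Prym variety. In \S3 we
choose a model of a cubic threefold, and a line on it, to which this applies. In
\S4 we deduce the criterion for potentially good reduction. The three theorems are
proved in \S5.

\subsection{Conventions}
Products and factors of principally polarised abelian varieties respect the
polarisations. A \emph{product of Jacobians} is a principally polarised abelian
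variety which, over an algebraic closure, is a product of Jacobians of smooth
projective curves.

In \S\S2--4, unless stated otherwise, $R$ is a complete discrete valuation ring
with fraction field $K$ and algebraically closed residue field $k$. A subscript $0$
denotes a special fibre. To \emph{extend $K$} is to replace it by a finite
extension, and $R$ by its integral closure there. We use the following standard
fact twice. If $Y$ is integral, flat and of finite type over $R$, then after
extending $K$ any given point of $Y_0(k)$ lifts to an $R$-point whose generic point
lies in a given dense open subset of $Y_K$.

\section{Reduction of Prym varieties in all characteristics}
In this section we show that an isolated singularity of a degenerating plane curve,
over which a double cover stays \'etale, produces a Jacobian factor in the
reduction of the Prym variety.

Let $\pi:\wt C\to C$ be an \'etale double cover of smooth projective geometrically
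connected curves over $K$, with $g(C)\geq 2$ and covering involution $\sigma$. Let
$i:P\to J\wt C$ be the Prym variety. It has a principal polarisation $\lambda_P$
such that the canonical polarisation $\lambda$ of $J\wt C$ restricts to $2\lambda_P$;
for characteristic $2$ see \cite[\S2]{Ciu}. Put
$j=\lambda_P^{-1}i^\vee\lambda:J\wt C\to P$. Then
\begin{equation}\label{ij}
ji=2,\qquad ij=1-\sigma,\qquad j^\vee\lambda_Pj=\lambda\circ(1-\sigma).
\end{equation}
For the second equality, note that both sides are $2$ on $P$ and $0$ on $\pi^*JC$.
The third follows from the second. Throughout this section we assume that $P$
extends to an abelian scheme $\mathcal{A}$ over $R$, and we write $A=\mathcal{A}_0$.

\subsection{Components moved by the involution}
Let $\mathcal{N}$ be a semistable model of $\wt C$ to which $\sigma$ extends, and let
$G$ be the dual graph of $\mathcal{N}_0$. The genus of a component will mean its
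geometric genus.

\begin{lemma}\label{graph}
The involution $\sigma$ acts trivially on $\HH_1(G,\ZZ)$, and $\mathcal{N}_0$ has a
component of positive genus.
\end{lemma}
\begin{proof}
The identity component of the N\'eron model of $J\wt C$ has special fibre
$\Pic^0(\mathcal{N}_0)$. This is an extension of the product of the Jacobians of the
normalised components by a torus with character group $\HH_1(G,\ZZ)$; see
\cite[Chapter 9]{BLR}. The maps $i$ and $j$ extend to N\'eron models. Since $A$ is
an abelian variety, $j$ kills the torus, and hence so does $1-\sigma=ij$. Since
$ji=2$ on $A\neq0$, the group $\Pic^0(\mathcal{N}_0)$ is not a torus.
\end{proof}

\begin{lemma}\label{moved}
Let $N$ be the normalisation of a component of $\mathcal{N}_0$ which is not preserved
by $\sigma$. Then $JN$ is a factor of $A$.
\end{lemma}
\begin{proof}
On a product, write $\equiv$ for isomorphism of line bundles up to pullbacks from the
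factors. For a smooth projective curve $Y$ with a rational point, the classes on
$Y\times Y$ modulo $\equiv$ correspond bijectively to homomorphisms
$u:JY\to JY^\vee$, by pulling back the Poincar\'e bundle along $1\times u$ and the
Abel--Jacobi maps. The canonical polarisation corresponds to $\OO(-\Delta)$; see
\cite[\S6]{Mil}.

Let $a:\wt C\to P$ be the composite of an Abel--Jacobi map with $j$. Let $\mathcal{P}$
be the Poincar\'e bundle on $\mathcal{A}\times_R\mathcal{A}$ defined by $\lambda_P$.
By \eqref{ij},
\begin{equation}\label{corr}
(a\times a)^*\mathcal{P}\equiv\OO(\Gamma_\sigma-\Delta)
\end{equation}
on $\wt C\times\wt C$, where $\Gamma_\sigma$ is the graph of $\sigma$.

Let $W\subset\mathcal{N}$ be obtained by deleting from the special fibre the nodes and
all components but the given one. Then $W$ is smooth over $R$, so $a$ extends to
$W\to\mathcal{A}$ by the N\'eron property. The scheme $W\times_RW$ is regular and its
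special fibre is an irreducible principal divisor. Its Picard group is therefore
that of its generic fibre, and likewise for $W$. Hence \eqref{corr} holds on
$W\times_RW$. As $W_0$ and $\sigma(W_0)$ are disjoint, $\Gamma_\sigma$ does not meet
$W_0\times W_0$.

The map $W_0\to A$ extends to $a_0:N\to A$, and we have shown that
$(a_0\times a_0)^*\mathcal{P}\equiv\OO(-\Delta)$ on $W_0\times W_0$. The complement of
this open set in $N\times N$ is a union of fibres of the projections, so the same
holds on $N\times N$. Thus the homomorphism $JN\to A$ induced by $a_0$ pulls the
polarisation of $A$ back to the canonical principal polarisation. Such a
homomorphism is the inclusion of a factor.
\end{proof}

\subsection{Singular points of plane curves}
We now produce a component to which Lemma \ref{moved} applies. Away from one point,
we assume nothing about the special fibre or the cover.

\begin{proposition}\label{factor}
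Suppose that $C$ is the generic fibre of a flat family $\mathcal{C}\subset\PP^2_R$ of
plane curves of degree $d\geq4$. Let $c$ be an isolated singular point of
$\mathcal{C}_0$. Suppose that $\pi$ extends to a finite \'etale cover
$\wt{\mathcal{U}}\to\mathcal{U}$ of an open neighbourhood of $c$ in $\mathcal{C}$.
Then $A$ has the Jacobian of a curve of positive genus as a factor.
\end{proposition}
\begin{proof}
Suppose not. After extending $K$, let $\mathcal{N}$ be the minimal semistable model
of $\wt C$ which dominates the normalisation of $\mathcal{C}$ in $\wt C$. This is the
stable hull of \cite{Liu}. It is unique, so $\sigma$ acts on it. By Lemma \ref{moved},
\begin{equation}\label{stable}
\text{every component of $\mathcal{N}_0$ of positive genus is preserved by $\sigma$.}
\end{equation}

Shrink $\mathcal{U}$ so that $\mathcal{U}_0$ is reduced. Then $\mathcal{U}$ and
$\wt{\mathcal{U}}$ are normal. Over $\mathcal{U}$, the map $\mathcal{N}\to\mathcal{C}$
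factors through a proper birational morphism
$h:\mathcal{N}|_{\mathcal{U}}\to\wt{\mathcal{U}}$. Let $c'$ be one of the two points
above $c$, and let $T=h^{-1}(c')$ with its reduced structure. It is connected, and
it is disjoint from $\sigma(T)$.

\emph{Step 1: $c$ is an ordinary node.} If $T$ is a point, then $h$ is an isomorphism
near $c'$ and the claim is clear. Suppose that $T$ is a curve. By \eqref{stable} its
components have genus $0$. Its dual graph has no cycle, since $\sigma$ would move
that cycle, contrary to Lemma \ref{graph}. Therefore $\HH^1(T,\OO_T)=0$.

Near $T$, the ideal of $T$ in $\mathcal{N}_0$ is supported on components which $h$
does not contract. So $R^1h_*\OO_{\mathcal{N}_0}$ vanishes at $c'$. By Nakayama's
lemma $R^1h_*\OO_{\mathcal{N}}$ vanishes there too. Since
$h_*\OO_{\mathcal{N}}=\OO_{\wt{\mathcal{U}}}$, it follows that
$\OO_{\wt{\mathcal{U}}_0}=h_*\OO_{\mathcal{N}_0}$ at $c'$. Let $r$ be the number of
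nodes at which $T$ meets the rest of $\mathcal{N}_0$. The local ring at $c'$ thus
consists of the functions on $r$ smooth branches which take a common value at $r$
marked points. It has embedding dimension $r$. As $c$ is a singular point of a plane
curve, $r=2$.

Choose one of the two branches at $c'$. Its strict transform meets $T$ in a node of
$\mathcal{N}_0$. Let $e$ be the corresponding edge of $G$, oriented away from the
chosen branch. We also write $e$ for the cochain which is $1$ on this edge and $0$
on the others. Note that $e$ and $\sigma e$ are different edges.

\emph{Step 2: removing $e$ does not disconnect $G$.} Let $C'\to\mathcal{C}_0$ be the
normalisation at $c$ alone. The dualising sheaf $\OO(d-3)$ of $\mathcal{C}_0$ is
globally generated, and $\HH^0(\omega_{C'})$ consists of its sections vanishing at $c$.
Hence $h^1(\OO_{C'})=h^1(\OO_{\mathcal{C}_0})-1$. Comparing Euler characteristics
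gives $h^0(\OO_{C'})=h^0(\OO_{\mathcal{C}_0})=1$.

Let $n$ be an odd prime invertible in $k$, and let $\zeta$ be a primitive $n$th root
of unity. Glue the trivial $\mu_n$-torsor on $C'$ by $\zeta$ at the two points above
$c$. This gives a torsor $\tau$ on $\mathcal{C}_0$. The associated line bundle has no
non-zero section, because $\HH^0(\OO_{C'})=k$.

By proper base change $\tau$ extends to $\mathcal{C}$. By semicontinuity, the
associated $n$-torsion line bundle on $C$ is non-trivial. Since $n$ is odd, taking
norms shows that its pullback to $\wt C$ is non-trivial. By proper base change again,
the pullback of $\tau$ to $\mathcal{N}_0$ is non-trivial. But this pullback is obtained
from the trivial torsor by regluing with $\zeta$ at $e$ and at $\sigma e$. If $e$
disconnected $G$, then so would $\sigma e$, and the pullback would be trivial.

\emph{Step 3: $\sigma$ preserves no component.} By Lemma \ref{graph}, the cochain
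$e-\sigma e$ is the coboundary of a function $\phi$ on the vertices of $G$. This
function is not constant, but it is constant on each connected component of
$G\setminus\{e,\sigma e\}$. By Step 2 there are exactly two such components. Call
them $G_1$ and $G_2$, where $\phi(G_2)=\phi(G_1)+1$. Then $e$ starts in $G_1$ and
$\sigma e$ starts in $G_2$. Hence $\sigma$ exchanges $G_1$ and $G_2$, and fixes no
vertex.

By \eqref{stable}, all components of $\mathcal{N}_0$ have genus $0$. This contradicts
Lemma \ref{graph}.
\end{proof}

\section{Cubic threefolds}
In this section we show that a smooth cubic threefold over $K$ acquires, after
extending $K$, a semistable model with isolated singularities. If this model is not
smooth, we find a line on it whose discriminant satisfies the hypotheses of
Proposition \ref{factor}.

\subsection{Semistable models}
We need very little of the classification of semistable cubics, and we prove what we
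need in all characteristics. For the complete picture over $\mathbb{C}$, see \cite{All}.

A cubic form $f(x_0,\dots,x_4)$ over $k$ is \emph{semistable} if some homogeneous
$\SL_5$-invariant of positive degree is non-zero at $f$. In that case one cannot give
the variables weights with sum $0$ so that every monomial of $f$ has positive weight.
So there are no coordinates in which $f$ has one of the following shapes.
\[
\begin{array}{cll}
 & \text{shape} & \text{weights}\\ \hline
\text{(a)} & f\in(x_4) & (-1,-1,-1,-1,4)\\
\text{(b)} & f\in(x_2,x_3,x_4)^2 & (-3,-3,2,2,2)\\
\text{(c)} & f\in(x_3,x_4^2) & (-3,-3,-3,7,2)\\
\text{(d)} & f=\alpha x_0x_1^2+H,\quad \alpha\in k & (-7,4,1,1,1)\\
\text{(e)} & f=x_0x_1x_2+H,\quad H\in(x_1,x_2)\quad & (-4,3,3,-1,-1)
\end{array}
\]
Here $H$ is a cubic form in $x_1,\dots,x_4$. By (a), a semistable cubic is integral.
By (b), it is not singular along a line.

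If $p=[1:0:0:0:0]$ is a singular point of a semistable cubic, we write
\begin{equation}\label{sing}
f=x_0Q(x_1,\dots,x_4)+H(x_1,\dots,x_4).
\end{equation}
By (d), the quadric $Q$ is either irreducible or a product of two independent linear
forms. The scheme $D=\mathbb{V}_+(Q,H)\subset\PP^3$ is a curve of degree $6$, which
parametrises the lines on the cubic through $p$. For $y\neq0$, the point $[x_0:y]$
is singular on the cubic if and only if
\begin{equation}\label{singD}
y\in D\quad\text{and}\quad x_0\,\mathrm{d}Q(y)+\mathrm{d}H(y)=0.
\end{equation}

\begin{lemma}\label{chordal}
A semistable cubic threefold $Y$ over $k$ with non-isolated singularities is the
secant variety of a rational normal quartic.
\end{lemma}
\begin{proof}
Let $\Sigma$ be an integral curve in the singular locus. It is not a line, and its
secant lines lie on $Y$.

Suppose that $\Sigma$ spans a plane, say $\mathbb{V}_+(x_3,x_4)$. This plane lies on
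$Y$, so $f\equiv x_3q+x_4q'$ modulo $(x_3,x_4)^2$, where $q$ and $q'$ are quadratic forms
in $x_0,x_1,x_2$. Both vanish on $\Sigma$, so they are linearly dependent. Then $f$ has
shape (c) in suitable coordinates, which is impossible.

Thus $\Sigma$ is not a plane curve. Its secant variety therefore has dimension $3$ and
equals $Y$. In particular $\Sigma$ spans $\PP^4$. Use \eqref{sing} at a smooth point $p$
of $\Sigma$, and let $\Sigma'\subset D$ be the projection of $\Sigma$ from $p$. By
\eqref{singD}, $D$ is non-reduced along $\Sigma'$, so $\deg\Sigma'\leq3$.

The projection is birational. Otherwise some line would meet $\Sigma$ in a scheme of
length at least $3$. The partial derivatives of $f$, being quadrics, would vanish on
this line of $Y$, which is impossible. Hence $\deg\Sigma\leq4$, and $\Sigma$ is a
rational normal quartic.
\end{proof}

\begin{proposition}\label{model}
Let $X$ be a smooth cubic threefold over $K$. After extending $K$, it is the generic
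fibre of a cubic $\mathcal{X}\subset\PP^4_R$ such that $\mathcal{X}_0$ is semistable and
has at most isolated singularities.
\end{proposition}
\begin{proof}
Let $V\cong\mathbb{A}^{35}_R$ be the space of cubic forms, and let $f\in V(K)$ define
$X$. By Seshadri's theorems \cite{Ses}, the algebra $B=\OO(V)^{\SL_5}$ is finitely
generated over $R$, and $V\to\Spec B$ sends closed invariant sets to closed sets.

Choose homogeneous generators $I_1,\dots,I_m$ of $B$ of positive degree. They do not
all vanish at $f$, since the discriminant does not. After extending $K$ and scaling
$f$, all the $I_\nu(f)$ lie in $R$ and one of them is a unit. They define a section of
$\Spec B$.

Let $O\subset V$ be the closure of the orbit of $f$. Its image in $\Spec B$ is closed,
so it is the whole section. Thus $O_0$ is non-empty, and all its points are semistable.
A smooth cubic has a finite group of linear automorphisms \cite{MM}, so $\dim O_K=24$.
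By flatness, $\dim O_0=24$.

Rational normal quartics form a family of dimension $21$. The equations of their
secant varieties therefore form a set of dimension at most $22$. Choose a point of
$O_0(k)$ outside this set, and lift it to an $R$-point of $O$ with generic point in the
orbit of $f$. By Lemma \ref{chordal}, this is the required model.
\end{proof}

\subsection{Lines on the model}
We now attach a double cover to a singular model.

Projection from a line $l$ on a cubic threefold gives a family of residual conics over
the plane $\PP^2$ of planes containing $l$. The degenerate conics lie over the zero
locus $C$ of the half-discriminant, which is a quintic form. The lines in these conics
are parametrised by a scheme $\wt C\to C$. As in \cite{Ciu}, a line on a smooth cubic is
\emph{good} if $C$ is a smooth curve and $\wt C\to C$ is an \'etale double cover. The
curve $\wt C$ is then geometrically connected. Good lines form an open subset of the
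Fano scheme $F(X)$, which is a smooth geometrically connected surface. This subset is
non-empty unless $X$ is geometrically the Fermat cubic in characteristic $2$. For all
of this see \cite[\S4]{Ciu}.

\begin{lemma}\label{line}
Let $Y$ be a semistable cubic threefold over $k$ with isolated singularities, and let
$p$ be a singular point. There is a plane which cuts $Y$ in two distinct lines through
$p$ and a line $l_0$ not through $p$. Moreover $F(Y)$ has dimension at most $2$ at $l_0$.
\end{lemma}
\begin{proof}
Use \eqref{sing}, and let $\beta(a,b)=Q(a+b)-Q(a)-Q(b)$. We claim that
$\beta(a,b)\neq0$ for some $a,b\in D$.

Suppose that $Q$ is irreducible. It then has at most one singular point. By
\eqref{singD}, every other singular point of $D$ comes from a singular point of $Y$.
So $D$ is generically reduced, and its points span at least a plane. If $\beta$
vanished on $D\times D$, then $Q$ would vanish on this plane, which is absurd.

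Suppose instead that $Q=x_1x_2$. By (e), the line $\mathbb{V}_+(x_1,x_2)$ is not
contained in $D$. So we may take $a$ on $\mathbb{V}_+(x_1,H)$ and $b$ on
$\mathbb{V}_+(x_2,H)$, both off this line. This proves the claim.

Now $Q(sa+tb)=\beta(a,b)st$ and $H(sa+tb)=st\,\mu(s,t)$, with $\mu$ linear. On the plane
spanned by $p$, $a$ and $b$ we get
\[
f=st\bigl(\beta(a,b)x_0+\mu(s,t)\bigr).
\]
The last factor defines $l_0$.

Consider the lines on $Y$ which miss $p$, and whose projections from $p$ meet $Q$ in
exactly two points. They form an open neighbourhood of $l_0$ in $F(Y)$. On such a line
we have $x_0Q=-H$. So the two points lie on $D$, and they determine the line. This gives
the dimension bound.
\end{proof}

\begin{proposition}\label{cover}
Let $\mathcal{X}$ be as in Proposition \ref{model}. Suppose that $\mathcal{X}_0$ is
singular and that $X_{\overline K}$ has a good line. After extending $K$, there is a
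good line on $X$ whose double cover $\wt C\to C$ admits a family $\mathcal{C}$, a point
$c$ and an extension $\wt{\mathcal{U}}\to\mathcal{U}$ as in Proposition \ref{factor}.
\end{proposition}
\begin{proof}
Choose a singular point $p$ of $\mathcal{X}_0$, and take $l_0$ from Lemma \ref{line}.
The relative Fano scheme is locally cut out by four equations in the Grassmannian over
$R$, which is regular of dimension $7$. So its components through $l_0$ have dimension
at least $3$, and none of them lies in the special fibre. After extending $K$, we may
therefore lift $l_0$ to a line on $\mathcal{X}$ whose generic fibre is good.

Consider the resulting family of conics over $\PP^2_R$, with discriminant $\mathcal{C}$.
Let $c\in\PP^2(k)$ be the plane of Lemma \ref{line}. The conic above $c$ consists of two
distinct lines meeting at $p$. Near $c$, the ternary quadratic form thus has a rank $2$
subform $q$ with non-degenerate polar form. Splitting it off, we can write the conic as
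\[
q(x,y)+\delta z^2=0.
\]
This is valid in characteristic $2$ as well. The function $\delta$ is a unit multiple of
the half-discriminant. Over $\delta=0$ the two lines are given by the zeros of $q$, so
they form a finite \'etale double cover near $c$.

Since $p\notin l_0$, the total space of the family is isomorphic to $\mathcal{X}$ near
$p$. \'Etale locally at $p$, the cubic $\mathcal{X}_0$ is therefore given by
$xy+\delta_0=0$. Its singular locus is $x=y=\delta_0=\mathrm{d}\delta_0=0$. As $p$ is an
isolated singular point, $\delta_0$ is not zero and $c$ is an isolated singular point of
$\mathcal{C}_0$. In particular $\mathcal{C}$ is flat over $R$.
\end{proof}

\section{Intermediate Jacobians}
In this section we recall the properties of intermediate Jacobians that we need, and
combine the previous two sections.

\subsection{The theta divisor}
The following results of Ciurca hold in all characteristics.

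\begin{proposition}\label{recall}
Let $X$ be a smooth cubic threefold over any field.
\begin{enumerate}
\item \cite[Theorem B and \S6.2]{Ciu} There is a principally polarised abelian scheme
over the space $U\subset\PP^{34}_\ZZ$ of smooth cubics whose fibre at any field-valued
point is the intermediate Jacobian.
\item \cite[\S5.3]{Ciu} If $X$ has a good line, then $JX$ is the principally polarised
Prym variety of the associated double cover.
\item \cite[\S5.5 and \S6.4]{Ciu} $JX$ is the Albanese variety of $F(X)$, compatibly with
specialisation. The image of the difference map $F(X)\times F(X)\to JX$ is a theta
divisor $\Xi_X$. The projectivised tangent cone of $\Xi_X$ at $0$ is the cubic $X$.
\end{enumerate}
\end{proposition}

\noindent The divisor $\Xi_X$ is symmetric. If $\mathcal{X}$ is a smooth cubic over $R$
with generic fibre $X$, then the relative difference map shows that the specialisation
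of $\Xi_X$ contains $\Xi_{\mathcal{X}_0}$. The two divisors define the same polarisation,
so they are equal.

\begin{lemma}\label{notjac}
Let $(A,\Theta)$ be a principally polarised abelian fivefold over a field. If the
projectivised tangent cone of $\Theta$ at some point is a smooth cubic, then $A$ is not
a product of Jacobians.
\end{lemma}
\begin{proof}
By Kempf's theorem \cite{Kem}, the tangent cone to the theta divisor of a Jacobian is
defined by the determinant of a matrix of linear forms. Taking block diagonal matrices,
the same is true for a product of Jacobians. The $3\times3$ matrices of rank at most $1$
have codimension $4$. So a determinantal cubic in $\PP^4$ is singular.
\end{proof}

\subsection{Potentially good reduction}
We first show that a single Jacobian factor is enough.

\begin{lemma}\label{decomp}
Let $X$ be a smooth cubic threefold over $K$, and suppose that $JX$ has good reduction
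$A$. If $A$ is decomposable, then it is a product of Jacobians.
\end{lemma}
\begin{proof}
Every principally polarised abelian variety of dimension at most $3$ is a product of
Jacobians \cite{OU}. So we may assume that $A=E\times A'$, with $E$ an elliptic curve.

Write $\theta$ for the class of a principal polarisation in $\ell$-adic cohomology. In
characteristic $0$, the Fano surface has class $\theta^3/3!$ in the intermediate Jacobian
\cite[\S13]{CG}. The existence of an effective cycle of this class on a geometric fibre
is preserved by specialisation. Every smooth cubic lifts to characteristic $0$. By
Proposition \ref{recall}(1), such a cycle therefore exists on $JX_{\overline K}$, and
hence on $A$.

Intersect it with a general fibre of $A\to E$. We get an effective $1$-cycle of class
$\theta^3/3!$ on the fourfold $A'$. By the criterion of Matsusaka and Hoyt \cite{Hoy},
a principally polarised abelian variety of dimension $g$ with an effective cycle of
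class $\theta^{g-1}/(g-1)!$ is a product of Jacobians.
\end{proof}

\begin{proposition}\label{potential}
Let $X$ be a smooth cubic threefold over $K$. Suppose that $JX$ has good reduction $A$,
and that $A$ is not a product of Jacobians. After extending $K$, the cubic $X$ has a
smooth model in $\PP^4_R$.
\end{proposition}
\begin{proof}
If $X_{\overline K}$ has no good line, then it is the Fermat cubic in characteristic $2$,
and the claim is clear. Otherwise, take the model $\mathcal{X}$ of Proposition \ref{model},
and suppose that $\mathcal{X}_0$ is singular. By Propositions \ref{cover}, \ref{recall}(2)
and \ref{factor}, the Jacobian of a curve of positive genus is a factor of $A$. So $A$ is
either a Jacobian or decomposable. By Lemma \ref{decomp} it is a product of Jacobians,
which is a contradiction.
\end{proof}

\section{Applications}
In this section we prove the three theorems stated in the introduction.

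\subsection{The criterion for good reduction}
To pass from potentially good reduction to good reduction, we take the tangent cone of
the theta divisor as our model.

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $S$ and $\mathcal{A}$ be as in the second part of the theorem. The symmetric
rigidified line bundles which induce the polarisation form a torsor under
$\mathcal{A}^\vee[2]$. This torsor is finite over $S$, and $S$ is normal. So the generic
section given by $\Xi_X$ extends to a line bundle $L$ on $\mathcal{A}$. The direct image
of $L$ is invertible and commutes with base change. Hence $\Xi_X$ extends to a symmetric
relative effective Cartier divisor $\Theta\subset\mathcal{A}$.

The infinitesimal neighbourhoods of the zero section are flat over $S$. So a local
equation of $\Theta$ vanishes to order at least $3$ along the zero section, since it
does so generically. Its cubic term is a cubic form $\varphi$ on
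$\operatorname{Lie}\mathcal{A}$ with values in a line bundle. Generically, $\varphi$
defines $X$. Let $Z\subset S$ be the zero scheme of the discriminant of $\varphi$. This
is an effective Cartier divisor, and over $S\setminus Z$ the form $\varphi$ defines a
family of smooth cubics extending $X$.

If $s\notin Z$, then $\mathcal{A}_s$ is not a product of Jacobians, by Lemma \ref{notjac}.
Conversely, let $s$ be a non-generic point such that $\mathcal{A}_s$ is not a product of
Jacobians. Choose a complete discrete valuation ring $R'$ with algebraically closed
residue field, and a map $\Spec R'\to S$ which sends the generic point to the generic
point and the closed point to $s$. By Proposition \ref{potential}, we may assume that $X$
has a smooth model $\mathcal{X}$ over $R'$.

An abelian scheme over $R'$ is determined by its generic fibre. So $\mathcal{A}_{R'}$ is
the intermediate Jacobian of $\mathcal{X}$. By flatness $\Theta_{R'}$ is the closure of
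its generic fibre, so its special fibre is $\Xi_{\mathcal{X}_0}$. Thus $\varphi_s$ defines
the smooth cubic $\mathcal{X}_0$ over the residue field of $R'$, and $s\notin Z$.

If $X$ extends to a family of smooth cubics near a point $s$, then it has a smooth model
over such a ring $R'$. The previous paragraph again gives $s\notin Z$. This proves the
second part of the theorem. The first part is the case $S=\Spec R$.
\end{proof}

Let $\mathcal{T}$ be the moduli stack of smooth cubic threefolds. It is separated and of
finite type over $\ZZ$ \cite{Ben}. Let $\mathcal{J}\subset\mathcal{A}_{5,1}$ be the locus of
products of Jacobians, which is closed \cite{Hoy}.

\begin{corollary}\label{proper}
The arithmetic Torelli map $\mathcal{T}\to\mathcal{A}_{5,1}\setminus\mathcal{J}$ of
\cite[\S6.2]{Ciu} is a proper morphism of stacks over $\ZZ$.
\end{corollary}
\begin{proof}
This follows from Theorem \ref{thmA} and the valuative criterion.
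\end{proof}

\subsection{The closure of the cubic locus}
Let $\mathcal{Z}\subset\mathcal{A}_{5,1}$ be the closure over $\ZZ$ of the image of $U$.
Since $U$ is irreducible, so is $\mathcal{Z}$, and it is the closure of its generic fibre.
That fibre has dimension $10$, by the Torelli theorem. We use the following part of the
main theorem of \cite{CML}. Over $\mathbb{C}$, the locus $\mathcal{Z}$ contains the
hyperelliptic Jacobians, and the products of an elliptic curve with the Jacobian of a
genus $4$ curve having a vanishing theta constant.

\begin{proof}[Proof of Theorem \ref{thmB}]
We first show that $\mathcal{Z}(k)$ consists of the intermediate Jacobians together with
the varieties (i)--(iv).

Let $A\in\mathcal{Z}(k)$. After enlarging $k$, it is the good reduction of some $JX$ over
a discrete valuation ring. Enlarging $k$ is harmless, because the conditions in question
are constructible. By Theorem \ref{thmA}, either $A$ is an intermediate Jacobian or
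$A=\prod JN_\nu$ for some curves $N_\nu$ of positive genus. In the latter case, the proof
of Theorem \ref{thmA} gives a symmetric theta divisor on $A$ of multiplicity at least $3$
at the origin. By the Riemann--Kempf theorem, there are theta characteristics
$\kappa_\nu$ on $N_\nu$ with
\[
\sum_\nu h^0(\kappa_\nu)\geq3.
\]
Clifford's theorem now gives (i) if there is one factor, and (ii) or (iii) if there are
two. Otherwise we are in case (iv).

Conversely, every variety on the list lifts to one of the same type in characteristic $0$.
Indeed, curves lift, and hyperelliptic curves lift as hyperelliptic curves. A
non-hyperelliptic $C_4$ as in (ii) is the intersection of a cubic with the cone
$x_1x_2=x_3^2$ in $\PP^3$, and we may lift the cubic. So it suffices to show that
$\mathcal{Z}(\mathbb{C})$ contains the list.

Types (i) and (ii) are given by \cite{CML}. A product of hyperelliptic Jacobians and
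elliptic curves is a limit of type (i), as one sees by gluing the curves in a chain at
fixed points of their involutions. This covers (iii), and the closed locus of products
with dimensions $(1,2,2)$.

It remains to treat products with dimensions $(1,1,3)$. On the closure of the Jacobian
locus in $\mathcal{A}_{4,1}$, the product of the even theta constants has a zero locus of
pure dimension $8$. This contains all products with dimensions $(1,3)$, since a sum of
two odd characteristics is even. The decomposable locus has dimension only $7$. So these
products are limits of Jacobians with a vanishing theta constant. Hence products with
dimensions $(1,1,3)$ are limits of type (ii).

Finally, $\mathcal{Z}$ is flat over $\ZZ$, so $\mathcal{Z}\otimes k$ has pure dimension $10$.
Each of the loci (i)--(iv) has dimension at most $9$. Therefore the intermediate Jacobians
are dense in $\mathcal{Z}\otimes k$.
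\end{proof}

\subsection{The Schottky problem}
In odd characteristic, a triple point at the origin of an odd theta divisor imposes only
five conditions. We use this to lift it to characteristic $0$.

\begin{proof}[Proof of Theorem \ref{thmC}]
The condition is necessary by \cite{Bea82}. In characteristic $0$ it is sufficient by
\cite{CMF}. Suppose that it holds over an algebraically closed field $k$ of characteristic
$p>2$. We may take $\Theta$ symmetric. Its singular point is then $2$-torsion, so we may
also assume that it is the origin. Let $\varphi$ be the cubic form defining the tangent
cone.

We claim that $\partial_v\varphi\neq0$ for every non-zero $v\in T_0A$. Otherwise
$\varphi=\alpha x_0^3+H(x_1,\dots,x_4)$ in suitable coordinates, where $\alpha=0$ unless
$p=3$. If $\alpha=0$, the cubic is a cone. If $p=3$, the four partial derivatives of $H$
satisfy the linear relation $\sum x_i\partial_iH=0$. They are then not a regular sequence,
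so they have a common zero $y\in\PP^3$. Solving $\alpha x_0^3+H(y)=0$ gives a singular
point of the cubic. This proves the claim.

Let $\Lambda=W(k)[[t_1,\dots,t_{15}]]$ be the universal deformation ring of the principally
polarised abelian variety $A$. Since $2$ is invertible, $\Theta$ extends to a symmetric theta
divisor over $\Lambda$. We may choose coordinates $x_0,\dots,x_4$ along the zero section
which are odd for $[-1]$. As the leading term $\varphi$ is odd, we may also choose an odd
local equation
\[
\vartheta=\sum_{i=0}^4a_ix_i+(\text{terms of degree at least }3).
\]
The $a_i$ lie in the maximal ideal of $\Lambda$.

The tangent space of $\Lambda/p$ is $\Sym^2T_0A$. By Welters' heat equation \cite{Wel}, the
derivative of $\vartheta$ in a direction $\eta$ is obtained by applying to $\vartheta$ a
second order differential operator on $A$. The symbol of this operator is $\eta$, up to a
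fixed non-zero constant. So the derivative of $\sum a_ix_i$ is, up to that constant, the
linear form $\sum\eta_{ij}\partial_i\partial_j\varphi$. If all these linear forms vanished
at some $v\neq0$, then all second derivatives of the quadric $\partial_v\varphi$ would
vanish. This contradicts the claim, as $p\neq2$. Hence the differentials of the $a_i$ are
independent on the tangent space, and $\Lambda/(a_0,\dots,a_4)$ is formally smooth over
$W(k)$.

Choose a $W(k)$-point of this quotient. It gives a lift $\mathcal{A}$ of $A$ whose theta
divisor has multiplicity $3$ along the zero section. The projectivised tangent cone is a
smooth cubic $\mathcal{X}$ over $W(k)$. The strict transform of the theta divisor in the
blow-up of the zero section is proper and flat with smooth special fibre, so it is smooth.
Thus the geometric generic theta divisor has a unique singular point, of multiplicity $3$.

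By \cite{CMF}, the geometric generic fibre of $\mathcal{A}$ is the intermediate Jacobian of
a smooth cubic. By Proposition \ref{recall}(3), this cubic is the geometric generic fibre
of $\mathcal{X}$. So $\mathcal{A}$ and the intermediate Jacobian of $\mathcal{X}$ become
isomorphic over a finite extension of $W(k)$. Taking special fibres gives
$A\cong J\mathcal{X}_0$.
\end{proof}

\begin{remark}
In characteristic $2$, the quadratic term of an odd local equation need not vanish when
its linear term does, and the count of five conditions breaks down. This is the step
which we cannot replace.
\end{remark}

\begin{thebibliography}{EGFS25}

\bibitem[Ach14]{Ach}
J.~Achter, \emph{Arithmetic Torelli maps for cubic surfaces and threefolds},
Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[ABH02]{ABH}
V.~Alexeev, Ch.~Birkenhake and K.~Hulek, \emph{Degenerations of Prym varieties},
J. Reine Angew. Math. \textbf{553} (2002).

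\bibitem[All03]{All}
D.~Allcock, \emph{The moduli space of cubic threefolds},
J. Algebraic Geom. \textbf{12} (2003).

\bibitem[Bea77]{Bea77}
A.~Beauville, \emph{Prym varieties and the Schottky problem},
Invent. Math. \textbf{41} (1977).

\bibitem[Bea82]{Bea82}
A.~Beauville, \emph{Les singularit\'es du diviseur $\Theta$ de la jacobienne
interm\'ediaire de l'hypersurface cubique dans $\PP^4$}, in Algebraic threefolds,
Lecture Notes in Math. \textbf{947}, Springer, 1982.

\bibitem[Ben13]{Ben}
O.~Benoist, \emph{S\'eparation et propri\'et\'e de Deligne--Mumford des champs de
modules d'intersections compl\`etes lisses}, J. Lond. Math. Soc. \textbf{87} (2013).

\bibitem[BLR90]{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CM08]{CM}
S.~Casalaina-Martin, \emph{Cubic threefolds and abelian varieties of dimension five.~II},
Math. Z. \textbf{260} (2008).

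\bibitem[CMF05]{CMF}
S.~Casalaina-Martin and R.~Friedman, \emph{Cubic threefolds and abelian varieties of
dimension five}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem[CML09]{CML}
S.~Casalaina-Martin and R.~Laza, \emph{The moduli space of cubic threefolds via
degenerations of the intermediate Jacobian}, J. Reine Angew. Math. \textbf{633} (2009).

\bibitem[Ciu24]{Ciu}
T.~Ciurca, \emph{Prym varieties and cubic threefolds over $\ZZ$}, arXiv:2409.15580.

\bibitem[CG72]{CG}
C.~H. Clemens and P.~A. Griffiths, \emph{The intermediate Jacobian of the cubic
threefold}, Ann. of Math. \textbf{95} (1972).

\bibitem[Col82]{Col}
A.~Collino, \emph{The fundamental group of the Fano surface I, II}, in Algebraic
threefolds, Lecture Notes in Math. \textbf{947}, Springer, 1982.

\bibitem[EGFS25]{EGFS}
P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge
conjecture for abelian varieties}, arXiv:2507.15704.

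\bibitem[GX26]{GX}
T.~Gong and S.~Xu, \emph{Irrationality of the first stabilization of a complex smooth
cubic threefold}, arXiv:2609.21642.

\bibitem[Hoy63]{Hoy}
W.~L. Hoyt, \emph{On products and algebraic families of Jacobian varieties},
Ann. of Math. \textbf{77} (1963).

\bibitem[Kem73]{Kem}
G.~Kempf, \emph{On the geometry of a theorem of Riemann},
Ann. of Math. \textbf{98} (1973).

\bibitem[Liu06]{Liu}
Q.~Liu, \emph{Stable reduction of finite covers of curves},
Compos. Math. \textbf{142} (2006).

\bibitem[MM64]{MM}
H.~Matsumura and P.~Monsky, \emph{On the automorphisms of hypersurfaces},
J. Math. Kyoto Univ. \textbf{3} (1964).

\bibitem[Mil86]{Mil}
J.~S. Milne, \emph{Jacobian varieties}, in Arithmetic geometry, Springer, 1986.

\bibitem[OU73]{OU}
F.~Oort and K.~Ueno, \emph{Principally polarized abelian varieties of dimension two or
three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{20} (1973).

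\bibitem[Ses77]{Ses}
C.~S. Seshadri, \emph{Geometric reductivity over arbitrary base},
Adv. Math. \textbf{26} (1977).

\bibitem[TZ26]{TZ}
Yu.~Tschinkel and Zh.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and
stable rationality}, arXiv:2608.20029.

\bibitem[Wel83]{Wel}
G.~E. Welters, \emph{Polarized abelian varieties and the heat equations},
Compos. Math. \textbf{49} (1983).

\end{thebibliography}

\end{document}
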